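\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}
\usepackage[totalwidth=480pt, totalheight=680pt]{geometry}

\title{Derived Invariant Chern Numbers in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}

\begin{document}

\maketitle

\begin{abstract}
We show that, up to scaling, the Euler characteristic $c_n$ and the number $c_1^n/n!$ are the only genera preserved by derived equivalences of smooth projective varieties over every field. In each positive characteristic, a derived invariant Chern number is a combination of the $c_1^jc_{n-j}$. In characteristic two, at most four of these are needed once $n \geq 8$.
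\end{abstract}

\section{Introduction}

Over any field, an equivalence between the derived categories of two smooth projective varieties has a Fourier--Mukai kernel. This is Orlov's theorem \cite{Orl}, which Olander \cite{Ola} extended to smooth proper varieties. One of its main uses is to carry invariants from one variety to the other, and here we ask which characteristic numbers can be carried across.

Write $D(X) = D^b_{coh}(X)$; all equivalences are exact and linear over the ground field. A \emph{Chern number} in dimension $n$ is a rational linear combination of the numbers $\int_X c_{i_1}\cdots c_{i_r}$ with $i_1+\dots+i_r = n$. A \emph{genus} is given by a complex linear combination of these numbers in each dimension, and is required to be multiplicative for products and to equal $1$ on a point. Either one is a \emph{derived invariant} if it takes the same value on any two smooth projective varieties with $D(X) \cong D(Y)$.

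\begin{thm}
Let $k$ be an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item[(1)] Every derived invariant Chern number of $n$-folds over $k$ is a linear combination of the numbers $c_1^jc_{n-j}$, $0 \leq j \leq n$.
\item[(2)] If $p=2$ and $n \geq 8$, every such Chern number is a linear combination of
\begin{equation*}
c_n, \qquad c_1c_{n-1}, \qquad c_1^{n-2}c_2, \qquad c_1^n.
\end{equation*}
\item[(3)] If $p=2$, a genus is a derived invariant over $k$ if and only if it is $t^nc_n$ or $t^nc_1^n/n!$ for some $t \in \mathbf{C}$.
\end{enumerate}
\end{thm}

The genera in (3) are derived invariants over any field (Lemma 7), so (3) also lists the genera which are derived invariants over all fields at once. By (1), in every positive characteristic the multiples of $c_n$ are the only derived invariant Chern numbers modulo those divisible by $c_1$.

The best earlier restriction that we know of comes from flops. Classical flops are derived equivalences \cite{BO}, and Totaro \cite{Tot} proved that the Chern numbers they preserve are exactly those given by the complex elliptic genus. In dimension $n$ this leaves about $n^3/144$ candidates, which the Theorem reduces to $n$, and to four when $p=2$. Antieau and Bragg \cite[Theorem 5.33]{AnB} showed that the numbers $\chi(\Omega^i)$ of threefolds are derived invariants in characteristic $p$, while Addington, Bragg and Petrov \cite{AdB} showed that individual Hodge numbers need not be. Characteristic zero is different: there $\chi(\cO)$ is a derived invariant of fourfolds \cite{Abu1}, so (1) fails, and the signature is a derived invariant too (see \cite{Abu2} and its references).

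We do not decide whether $c_1c_{n-1}$ and $c_1^{n-2}c_2$ are derived invariants, nor whether (2) and (3) hold for odd $p$.

As in \cite{Tot}, and in Kotschick's determination of the topologically invariant Chern numbers \cite{Kot}, the proof consists of finding enough elements of an ideal in the cobordism ring. We keep track of the numbers $c_1^jc_{n-j}$ with the polynomial
\begin{equation*}
e(X) = \int_X \exp(ac_1)\sum_i s^ic_i = \sum_{j=0}^n \frac{a^js^{n-j}}{j!}\int_X c_1^jc_{n-j} \ \in \bQ[a,s],
\end{equation*}
which is multiplicative for products.

In Section 2, we check that Kawamata's equivalences between crepant toroidal models \cite{Kaw} exist in characteristic $p$, and we recall Totaro's flops. In Section 3, we extend Mukai's duality \cite{Muk} to quotients of products of degenerating elliptic curves.

Section 4 combines these to build a pair of fourfolds and a pair of sixfolds in every characteristic. As in \cite{AdB}, they are dual abelian fibrations related by an inseparable isogeny, and the kernel of the isogeny moves with the base point as in Moret-Bailly's families \cite{MB}. Our fibrations have totally degenerate fibres, and these make the Chern numbers differ.

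Those examples do not change $e$. In Section 5, we change it by means of a duality which is special to characteristic two, between fibrations all of whose fibres are non-reduced. The Theorem is proved in Section 6.

\section{Crepant Toroidal Models}

Throughout, $k$ is algebraically closed of characteristic $p$. Our stacks are separated and of finite type over $k$. We call one \emph{tame} if its stabilizers are finite and linearly reductive. On a tame stack the perfect complexes are the compact objects of $D_{qc}$, and they generate it \cite{HR}. For an integral functor relative to a base, being an equivalence can be checked \'etale or smooth locally on the base. Functors between derived categories are derived.

Let $V$ be a toroidal embedding without self-intersection \cite{KKMS}. Thus the boundary components of $V$ are normal, and \'etale locally $V$ is the product of an affine toric variety and an affine space. We call $V$ \emph{Gorenstein toroidal} if its reduced boundary is Cartier. The cones of $V$ are then cones over lattice polytopes placed at height one, and these polytopes form a complex $\Pi(V)$.

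The vertices of a triangulation $\mathcal{T}$ of $\Pi(V)$ will always be lattice points. We say $\mathcal{T}$ is \emph{projective} if its simplices are the domains of linearity of a continuous function which is convex on each cell. In that case it defines a projective birational morphism $V_\mathcal{T} \to V$. If $E_1,\dots,E_r$ are the boundary components of $V_\mathcal{T}$, put
\begin{equation*}
\cV_\mathcal{T} = \Big[\, \underline{\mathrm{Spec}} \bigoplus_{d \in \mathbf{Z}^r} \cO_{V_\mathcal{T}}\Big(\sum d_iE_i\Big) \Big/ \bG_m^r \Big].
\end{equation*}
Locally on $V$ this is the usual toric stack of a simplicial fan, times an affine space. So it is smooth and tame, and it is a scheme in codimension one. It equals $V_\mathcal{T}$ if $\mathcal{T}$ is unimodular. We will obtain unimodular triangulations from the following result.

\begin{lemma}[{\cite[Chapter III, Theorem 4.1]{KKMS}}]
For every finite complex $\Pi$ of lattice polytopes, there is an integer $\nu \geq 3$ such that the dilation $\nu\Pi$ has a projective unimodular triangulation.
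\end{lemma}

In characteristic zero the next statement is due to Kawamata \cite{Kaw}. We give the proof because we need to allow stabilizers of order divisible by $p$.

\begin{prop}
Let $V$ be Gorenstein toroidal, and let $\mathcal{T}, \mathcal{T}'$ be projective triangulations of $\Pi(V)$. Then $D(\cV_\mathcal{T}) \cong D(\cV_{\mathcal{T}'})$.
\end{prop}

\begin{proof}
\underline{Step 1:} Reduction to one circuit.

A real function on the set of lattice points of $\Pi(V)$ subdivides every cell, by means of the lower convex hull of its graph. Each minimal affine relation
\begin{equation}\label{circuit}
\sum \alpha_iv_i = \sum \beta_jv'_j, \qquad \alpha_i,\beta_j \in \mathbf{Z}_{>0}, \qquad \sum \alpha_i = \sum \beta_j = N,
\end{equation}
among the lattice points of a cell defines a hyperplane in the space of functions. Each chamber of this arrangement gives a projective triangulation, and every projective triangulation comes from a chamber. We may therefore assume that $\mathcal{T}$ and $\mathcal{T}'$ come from adjacent chambers.

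A general point of the common wall gives a subdivision, hence a modification $V_0 \to V$. The lattice points on a face of the corresponding lower hull are either affinely independent or satisfy the single relation \eqref{circuit}. Over the chart of $V_0$ belonging to a face of the first kind, the two stacks agree. A face of the second kind is triangulated by omitting one $v_i$ at a time on one side of the wall, and one $v'_j$ at a time on the other \cite[Chapter 7]{GKZ}. Over its chart the two stacks are, up to an affine space factor,
\begin{equation*}
\cV_+ = [\{x \neq 0\}/\Gamma], \qquad \cV_- = [\{y \neq 0\}/\Gamma] \qquad \text{inside} \qquad [\mathrm{Spec}\, k[x_i,y_j,z_l]/\Gamma].
\end{equation*}
Here $\Gamma$ is diagonalizable and has a cocharacter $\lambda$ with weights $(\alpha_i,-\beta_j,0)$.

\underline{Step 2:} The equivalence.

Let $\mathcal{W}$ be the quotient of $\{(x,y,z,\epsilon) : x \neq 0, y \neq 0\}$ by $\Gamma \times \bG_m$, where $\bG_m$ has weights $(0,\beta_j,0,-1)$. It maps to $\cV_+$ and $\cV_-$ by
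\begin{equation*}
\mu_+ = (x_i,\epsilon^{\beta_j}y_j,z_l), \qquad \mu_- = (\epsilon^{\alpha_i}x_i,y_j,z_l).
\end{equation*}
Each map is the weighted blow-up of a boundary stratum, with exceptional divisor $E = \{\epsilon=0\}$. So these local roofs glue, and we get a global functor $\Phi = \mu_{+*}\mu_-^*$. We check locally on $V_0$ that it is an equivalence.

For a character $\chi$ of $\Gamma$, let $\cO(\chi)$ be the line bundle of functions of weight $\chi$, and put $d(\chi) = \langle \chi,\lambda\rangle$. Then $\mu_-^*\cO(\chi) = \mu_+^*\cO(\chi) \otimes \cO(d(\chi)E)$. The local cohomology of $k[y,\epsilon]$ along $y=0$ has $\bG_m$-weights at most $-N$, so $\mu_{+*}\cO(dE) = \cO$ for $0 \leq d < N$. Hence
\begin{equation*}
\Phi(\cO(\chi)) = \cO(\chi) \qquad \text{for } 0 \leq d(\chi) < N.
\end{equation*}
The Koszul complexes on $x$ and on $y$ show that these line bundles generate $D(\cV_+)$ and $D(\cV_-)$. The local cohomology of $k[x,y,z]$ along $x=0$ has $\lambda$-weights at most $-N$, and along $y=0$ it has $\lambda$-weights at least $N$. So on both sides, $\Ext^*(\cO(\chi),\cO(\chi'))$ is the weight space $k[x,y,z]_{\chi'-\chi}$, placed in degree zero. Since $\Phi$ is the identity over the dense torus, it is the identity on these spaces.
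\end{proof}

Let $s_n$ be the Chern number given by the sum of the $n$-th powers of the Chern roots. The next lemma is a special case of Totaro's calculation in \cite{Tot}.

\begin{lemma}
For each $n \geq 5$ there are derived equivalent smooth projective $n$-folds $F_n^+, F_n^-$ with the same $e$, $\chi(\cO)$, $\chi(\omega^{\otimes 2})$ and $\chi(\Omega^1)$, but with different $s_n$.
\end{lemma}

\begin{proof}
On $\bP^{n-3}$ let $A = \cO(1)\oplus\cO(2)$ and $A' = \cO^{\oplus 2}$. Let $\overline{F} \subset \bP(\cO \oplus A\otimes A')$ be the cone over $\bP(A)\times_{\bP^{n-3}}\bP(A')$. Let $F_n^\pm$ be its two small resolutions, with exceptional loci $\bP(A)$ and $\bP(A')$. They are derived equivalent by Step 2 above.

Both are toric of Picard rank three, so $\chi(\cO)=1$ and $\chi(\Omega^1)=-3$. Their canonical bundles are pulled back from $\overline{F}$, so the numbers $\chi(\omega^{\otimes 2})$ agree. The total Chern class of a smooth toric variety is the sum of its orbit closures. For either resolution this sum pushes forward to the sum of the orbit closures of $\overline{F}$, with those in the singular locus counted twice. So the polynomials $e$ agree.

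Apply Bott's formula to the action of $\bG_m$ which scales the cone. It shows that $s_n(F_n^+)-s_n(F_n^-)$ is the value at $\alpha=(1,2)$, $\beta=(0,0)$ of the polynomial $R(\alpha,\beta)-R(\beta,\alpha)$, where
\begin{equation*}
R(\alpha,\beta) = \sum_{(i,j)=(1,2),(2,1)} \frac{(\alpha_j-\alpha_i)^n+(\alpha_i+\beta_1)^n+(\alpha_i+\beta_2)^n}{(\alpha_j-\alpha_i)(\alpha_i+\beta_1)(\alpha_i+\beta_2)}.
\end{equation*}
This value is
\begin{equation*}
3-\frac{(-1)^n+2^{n+1}}{4} + \frac{d}{dt}\Big|_{t=0}\frac{(t+1)^n+(t+2)^n}{(t+1)(t+2)} = (n-5)2^{n-2}+\Big\lfloor \frac{n+5}{2}\Big\rfloor > 0. \qedhere
\end{equation*}
\end{proof}

\section{Duality Between Quotients and Covers}

Let $T$ be a smooth variety or a smooth tame stack. In this section products are taken over $T$. For $1 \leq i \leq g$, let $S_i \to T$ be a flat, projective, generically smooth family whose fibres are elliptic curves or polygons of rational curves. Let $\sigma_i$ be a section in the smooth locus. We assume that the fibre components of the smooth locus which meet $\sigma_i$ form a group scheme $G_i$ acting on $S_i$. Put
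\begin{equation*}
M = \prod S_i, \qquad G = \prod G_i, \qquad \sigma = \prod \sigma_i,
\end{equation*}
and assume that $M$ and the $S_i$ are smooth over $k$.

On $S_i \times S_i$, let $P_i$ be the ideal sheaf of the diagonal, twisted by $\cO(\sigma_i)\boxtimes\cO(\sigma_i)$ and by the line bundle from $T$ which makes it trivial on $\sigma_i\times S_i$ and on $S_i\times\sigma_i$. It is flat over both factors. Put $P = P_1\boxtimes\cdots\boxtimes P_g$ on $M\times M$. In any characteristic, the ideal of the relative diagonal of a projective Gorenstein genus one fibration with fibrewise trivial dualizing sheaf is the kernel of an auto-equivalence \cite{HLS}. Applying this to one factor at a time shows that $\Phi_P$ is an auto-equivalence of $D(M)$.

Let $L$ be the line bundle $P|_{G\times M}$, and let $\mathrm{act} : G\times M\times M \to M\times M$ be the action on the first copy of $M$.

\begin{lemma}
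The line bundle $L$ is a commutative extension of $G\times M$ by $\bG_m$ over $M$, split over $\sigma$. There is an isomorphism
\begin{equation}\label{square}
\mathrm{act}^*P \cong pr_{13}^*L\otimes pr_{23}^*P
\end{equation}
which is compatible with the group law of this extension.
\end{lemma}

\begin{proof}
We may assume $g=1$. Where $M \to T$ is smooth, $P$ is a Poincar\'e bundle, and the lemma is the theorem of the square. We show that the isomorphism \eqref{square} extends over all of $T$.

The space $M\times M$ is a local complete intersection which is singular only at pairs of nodes, so it is normal. The two sides of \eqref{square} are reflexive of rank one. The fibres of $G$ are connected, so the divisor of the rational map between the two sides has the form $\sum n_Z\, (G\times Z)$, where $Z$ runs over the prime divisors of $M\times M$ above the discriminant. The map is the identity along the zero section of $G$, so every $n_Z$ vanishes.

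Restricting \eqref{square} to $G\times G\times M$ gives the group law. The required identities hold because they hold on a dense open subset.
\end{proof}

Now let $H \subset G$ be a finite flat subgroup scheme, with Cartier dual $H^\vee$. The splittings of the extension $L|_{H\times M}$ form an $H^\vee$-torsor $\pi : \widetilde{M} \to M$, and $\sigma$ lifts to a section $\tilde\sigma$ of $\widetilde{M}$. Let $q : M \to [M/H]$ be the quotient map. Where $M$ is an abelian scheme, $\widetilde{M}$ is the dual of $M/H$ \cite[\S 15]{Mum}.

\begin{prop}
If $[M/H]$ is tame, there is a $T$-linear equivalence $\Phi : \mathrm{Perf}(\widetilde{M}) \to \mathrm{Perf}([M/H])$ with $q^*\Phi \cong \Phi_P\pi_*$.
\end{prop}

\begin{proof}
The tautological splitting and \eqref{square} make $(1\times\pi)^*P$ equivariant for $H$. So it descends to a sheaf $Q$ on $[M/H]\times\widetilde{M}$. The functor $\Phi = \Phi_Q$ on $D_{qc}$ satisfies $q^*\Phi \cong \Phi_P\pi_*$.

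Let $q_!$ be the left adjoint of $q^*$. The natural map $P \to (1\times\pi)_*(1\times\pi)^*P$ is adjoint to a map
\begin{equation*}
(q\times 1)_!P \to (1\times\pi)_*Q.
\end{equation*}
We claim that this is an isomorphism. The claim is fppf local on the second factor $M$, so we may assume that the extension splits. Then $P$ descends to a sheaf $\overline{P}$, and the map is $\overline{P}$ tensored with the $H$-linear map $\cO(H)^\vee \to \cO(H^\vee)$ which sends $1$ to $1$. That map is an isomorphism by Cartier duality.

Thus $q_!\Phi_P \cong \Phi\pi^*$. For $K \in D(M)$ and $K' \in D_{qc}(\widetilde{M})$, consider the composition
\begin{equation*}
\Hom(K,\pi_*K') = \Hom(\pi^*K,K') \xrightarrow{\ \Phi\ } \Hom(q_!\Phi_PK,\Phi K') = \Hom(\Phi_PK,\Phi_P\pi_*K').
\end{equation*}
By construction it is the map induced by $\Phi_P$, so it is bijective. Since $\pi_*$ and $q^*$ are conservative, the objects $\pi^*K$ generate $\mathrm{Perf}(\widetilde{M})$, and their images $q_!\Phi_PK$ generate $\mathrm{Perf}([M/H])$. The result follows.
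\end{proof}

\section{Fourfolds and Sixfolds in Every Characteristic}

Take a component of the compactified modular curve of some full level which is at least $3$ and prime to $p$. The Hasse invariant has simple zeros on it, so extracting its $(p-1)$-st root gives a smooth connected curve $C$, the Igusa curve \cite[Chapter 12]{KM}. Let $S \to C$ be the universal elliptic surface, $\omega$ its Hodge bundle, and $h \in H^0(C,\omega)$ the root. Put $\ell = \deg\omega > 0$. The singular fibres of $S$ are polygons with at least three sides, and together they have $12\ell$ sides. The section $h$ vanishes simply at the supersingular points and nowhere else.

Let $g \leq 3$. On $C^g$, write $\omega_i, h_i$ for the pullbacks from the $i$-th factor, and $R_i$ for the divisor of $h_i$. Let $B = B_g$ be obtained from $C^g$ by blowing up the triple intersection of the $R_i$ (if $g=3$), and then the strict transforms of their double intersections. Locally on $B$, one of the $h_i$ is divisible by all the others. Let $R$ be the Cartier divisor which is defined locally by that $h_i$. Let $\Sigma \subset B$ be the normal crossings divisor on which some coordinate is a cusp. We call a point of $B$ a \emph{corner} if all its coordinates are cusps.

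We apply Section 3 with $T=B$, taking for $S_i$ the pullback of $S$ from the $i$-th factor. Write $M = M_g$ for the product. The rational section $1/h_i$ of $\mathrm{Lie}\, G_i = \omega_i^{-1}$ equals its own $p$-th power, because $h_i^{p-1}$ is the Hasse invariant. Hence $(1/h_1,\dots,1/h_g)$ spans a sub-bundle
\begin{equation*}
\cO_B(-R) \subset \mathrm{Lie}\, G
\end{equation*}
which is closed under $p$-th powers. Let $H \subset G$ be the corresponding subgroup of height one and order $p$.

Where no $h_i$ vanishes, $H \cong \mu_p$, and $H$ embeds in every $G_i$. Near any other point, $H$ embeds in $G_i$ for an index $i$ such that $h_i$ defines $R$. This $G_i$ is supersingular at the point, so it is an elliptic curve nearby. Put
\begin{equation*}
X_0 = M/H, \qquad Y_0 = \widetilde{M}.
\end{equation*}
These are projective varieties of dimension $2g$. The boundary of $M$, $X_0$ or $Y_0$ will mean the preimage of $\Sigma$. On $M$ it has simple normal crossings.

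\begin{lemma}
The variety $Y_0$ is smooth, and the boundary of $M$ pulls back to a simple normal crossings divisor on it. The action of $H$ on $M$ is free except at the $g$-tuples of nodes. Away from their images, $X_0$ is smooth with simple normal crossings boundary. At these images it is \'etale locally $\mathbf{A}^{2g}/\mu_p$, with non-zero weights $(w_1,-w_1,\dots,w_g,-w_g)$.
\end{lemma}

\begin{proof}
Where $H \cong \mu_p$, the map $\pi$ is \'etale. Elsewhere we have locally $M = S_i\times_BM'$, with $S_i$ an elliptic curve in which $H$ embeds. Then fppf locally on $M'$, the scheme $Y_0$ is the product of $M'$ with the dual of $S_i/H$. So $Y_0 \to M'$ is smooth, which proves the first assertion.

The action is free over the complement of the corners, since there $H$ embeds locally in an elliptic factor. Over a corner it is free at every point with a coordinate which is not a node. On the free locus, regularity of $M$ and of its boundary strata descends along the flat map $M \to X_0$.

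At a tuple of nodes, choose equations $x_i,y_i$ for the branches which are eigenvectors for $\mu_p$. Their weights are non-zero since $\mu_p$ embeds in $G_i$. They are opposite since $x_iy_i$ is a unit times a function on $B$.
\end{proof}

In particular $[M/H]$ is tame, and $X_0$ and $Y_0$ are Gorenstein toroidal.

\begin{lemma}
For every vector bundle $\xi$ on $B$ we have $\chi(X_0,\xi) = \chi_g\,\mathrm{rk}\,\xi$ and $\chi(Y_0,\xi) = \chi'_g\,\mathrm{rk}\,\xi$, where
\begin{equation*}
\chi_g = \frac{1+(p-1)(p+1)^g}{p}\,\ell^g, \qquad \chi'_g = p\,\ell^g.
\end{equation*}
\end{lemma}

\begin{proof}
The pushforward of $\cO_M$ to $B$ has class $\prod(1-\omega_i^{-1})$. So $\mathrm{td}(M)$ pushes forward to a zero-cycle of degree $\ell^g$. The cotangent complex of the torsor $\pi$ is the pullback of the co-Lie complex of $H^\vee$, which lives on $B$. Since $\pi$ has degree $p$, Riemann--Roch gives the formula for $Y_0$.

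For $X_0$ we use Proposition 2. We have $q^*\Phi(\cO_{\tilde\sigma}) = \Phi_P(\cO_\sigma) = \cO_M$, so $\Phi(\cO_{\tilde\sigma})$ is a line bundle. If $N$ is the normal bundle of $\tilde\sigma$, it follows that
\begin{equation*}
\chi(X_0,\xi) = \chi(\cO_{\tilde\sigma},\cO_{\tilde\sigma}\otimes\xi) = \sum_i(-1)^i\chi(B,\textstyle\bigwedge^iN\otimes\xi) = c_g(N^\vee)\,\mathrm{rk}\,\xi.
\end{equation*}
The ring of functions on $H^\vee$ is the restricted enveloping algebra of $\cO(-R)$. So its co-Lie complex has class $\cO(-R)-\cO(-pR)$, and
\begin{equation}\label{normal}
c(N^\vee) = \frac{1-R}{1-pR}\prod_i(1+R_i) = \Big(\frac1p+\frac{p-1}{p}\cdot\frac{1}{1-pR}\Big)\prod_i(1+R_i).
\end{equation}
We claim that $R^{g-|J|}\prod_{i\in J}R_i = \ell^g$ for every $J \subset \{1,\dots,g\}$. If $J$ is non-empty, this follows by induction on $g$, on restricting to a general fibre of $B \to C^J$. If $J$ is empty, it then follows from $\prod(R-R_i)=0$, which holds because the effective divisors $R-R_i$ have no common point. Substituting in \eqref{normal} gives $c_g(N^\vee) = \chi_g$.
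\end{proof}

We record that
\begin{equation}\label{deltas}
\chi_1-\chi'_1 = 0, \qquad \chi_2-\chi'_2 = (p^2-1)\ell^2, \qquad \chi_3-\chi'_3 = (p^2-1)(p+2)\ell^3.
\end{equation}
For $g \geq 2$ the singularities of $X_0$ are terminal, so we must change the base before we can resolve them crepantly.

\begin{prop}
In each of the dimensions $4$ and $6$ there are derived equivalent smooth projective varieties $X,Y$ with $e(X)=e(Y)$ and with the following property. The difference between the values of
\begin{equation*}
\big(\chi(\cO),\ \chi(\omega^{\otimes 2}),\ \chi(\Omega^1)\big)
\end{equation*}
on $X$ and on $Y$ is a positive multiple of $(1,1,4)$ in dimension $4$, and of $(p+2,\,p+2,\,6p-24)$ in dimension $6$.
\end{prop}

Here $\omega^{\otimes 2}$ is the square of the canonical bundle, as in Lemma 2.

\begin{proof}
Let $g=2$ or $3$.

\underline{Step 1:} Construction of $X$ and $Y$.

Form the pyramids of lattice height one over $\Pi(X_0)$ and over $\Pi(Y_0)$, and choose $\nu$ as in Lemma 1 for their disjoint union. Choose a line bundle $\mathcal{L}$ on $B$ such that $\mathcal{L}^j(-\Sigma)$ is very ample for all $j \geq 1$. Let $t$ be the equation of $\Sigma$, and let $u_j \in H^0(B,\mathcal{L}^{\nu-j}(-\Sigma))$ be general sections. In the total space of $\mathcal{L}$, with coordinate $z$, define $B'$ by
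\begin{equation*}
z^\nu = tu, \qquad u = u_0+u_1z+\dots+u_{\nu-1}z^{\nu-1}.
\end{equation*}
Then $B' \to B$ is finite and flat of degree $\nu$. The sections $tu_1z$ and $tu_2z^2$, as $u_1$ and $u_2$ vary, define an immersion of the open set $zt \neq 0$. So by Bertini, $B'$ is smooth away from $z=0$, even when $p$ divides $\nu$.

Let $U$ be the divisor of $u_0$. Then $\Sigma+U$ has simple normal crossings, so $U$ misses the corners. Enlarge the boundaries of $M$, $X_0$ and $Y_0$ by the preimage of $U$. Lemma 4 remains true, with the same proof.

Let $V_M, V_X, V_Y$ be the base changes of $M, X_0, Y_0$ to $B'$, with boundary $z=0$. Near its boundary, $V_M$ is a hypersurface in a smooth variety, on which $z^\nu$ equals a product of other coordinates. These are the equations of the boundary components over $\Sigma$, together with $u$ if $u_0$ vanishes at the point. The same holds for $V_Y$ and $V_X$, up to the quotient by $\mu_p$ in Lemma 4.

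Hence $B'$, $V_M$, $V_X$ and $V_Y$ are Gorenstein toroidal. Their boundary strata are those of $B$, $M$, $X_0$ and $Y_0$, and their complexes are dilated by $\nu$. The complexes $\Pi(V_X)$ and $\Pi(V_Y)$ map to the dilated pyramids, by maps which identify each cell with a cell. So they have projective unimodular triangulations. Let $X \to V_X$ and $Y \to V_Y$ be the resulting smooth projective varieties.

\underline{Step 2:} $D(X) \cong D(Y)$.

The cells of $\Pi(B')$ are simplices. Let $T$ be the smooth tame stack given by this trivial triangulation. On $T$, a local equation $t_i$ of the cusps in the $i$-th coordinate is a unit times $\tau_i^\nu$, and the divisors $\tau_i=0$ are smooth and transverse. The pullback of $S_i$ to $T$ therefore has singularities $x_iy_i = \tau_i^\nu$. Their minimal resolution $S'_i \to T$ is again a family of elliptic curves and polygons, and $G_i$ acts on it. The product $M'$ of the $S'_i$ over $T$ is smooth. Its extension $L$ is pulled back from $M$, so $\widetilde{M'} = Y_0\times_MM'$.

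The stack $M'$ is locally toric over $V_M$, it is a scheme in codimension one, and the divisor of $z$ on it is reduced. So it is the stack of a triangulation of $\Pi(V_M)$, namely the one cut out by the hyperplanes
\begin{equation*}
\nu\,\mathrm{ord}(x_i) = j\,\mathrm{ord}(t_i), \qquad 0<j<\nu.
\end{equation*}
The function $\sum_{i,j}|\nu\,\mathrm{ord}(x_i)-j\,\mathrm{ord}(t_i)|$ shows that this triangulation is projective.

The same hyperplanes give projective triangulations of $\Pi(V_Y)$ and $\Pi(V_X)$. We claim that their stacks are $\widetilde{M'}$ and $[M'/H]$. The torsor $V_Y \to V_M$ pulls equations of boundary components back to equations of boundary components, so it commutes with the formation of the stacks. The same is true of $V_M \to V_X$ away from the tuples of nodes. At such a tuple, passing from $V_M$ to $V_X$ enlarges the lattice by index $p$ and keeps the vertices. This replaces the toric stack by its quotient by $\mu_p = H$, and the claim follows.

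In particular, both stacks are smooth and tame. Propositions 1 and 2 give
\begin{equation*}
D(X) \cong D([M'/H]) \cong D(\widetilde{M'}) \cong D(Y).
\end{equation*}

\underline{Step 3:} The numbers $\chi(\cO)$ and $\chi(\omega^{\otimes 2})$.

Let $Z$ be $X$ or $Y$, with its map $f : Z \to B'$. The structure sheaf of $Z$ pushes forward to that of $V_Z$. A vector bundle $\xi$ on $B'$ pushes forward to a bundle of rank $\nu\,\mathrm{rk}\,\xi$ on $B$. So Lemma 5 gives
\begin{equation}\label{chi}
\chi(X,f^*\xi) = \nu\chi_g\,\mathrm{rk}\,\xi, \qquad \chi(Y,f^*\xi) = \nu\chi'_g\,\mathrm{rk}\,\xi.
\end{equation}

The relative logarithmic cotangent bundle of $V_M \to B'$ is $\bigoplus\omega_i$. The cotangent complexes of the torsors $V_Y \to V_M \to [V_M/H]$ are pulled back from $B$. The toroidal maps $[V_M/H] \to V_X$ and $Z \to V_Z$ are log \'etale. Intersection numbers can be computed after base change along the finite surjection $V_M \to V_X$. It follows that, in intersection numbers, $\Omega^1_Z(\log)$ may be replaced by a class of rank $2g$ pulled back from $B'$.

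The boundary of $Z$ is the divisor of $z$, whose line bundle is $f^*\mathcal{L}$. So $c_1(Z)$ also comes from $B'$. By \eqref{chi} and Riemann--Roch, both $\chi(\cO)$ and $\chi(\omega^{\otimes 2})$ differ by $\nu(\chi_g-\chi'_g)$ between $X$ and $Y$.

\underline{Step 4:} $e(X)=e(Y)$.

With $E$ running over the boundary components of $Z$, we have
\begin{equation*}
c(T_Z) = c(T_Z(-\log))\prod_E(1+E).
\end{equation*}
The product is the sum of the closed strata of $Z$, including $Z$ itself. The only strata of $M$ which are generically finite over their image in $B$ are the tuples of nodes. So $f$ lowers the dimension of every positive-dimensional stratum of $Z$. By Step 3, $c_1^jc_{2g-j}=0$ for $j>0$.

The number $c_{2g}$ counts the simplices of dimension $2g-1$. Each tuple of nodes of $M$ contributes $p\nu^{2g-1}$ of them to both $X$ and $Y$. For $X$ they fill one cell, whose lattice is enlarged by index $p$. For $Y$ they fill $p$ cells.

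\underline{Step 5:} The number $\chi(\Omega^1)$.

The residue sequence gives
\begin{equation*}
\chi(\Omega^1_Z) = \chi(\Omega^1_Z(\log))-\sum_E\chi(\cO_E).
\end{equation*}
By Step 3, the first term differs by $2g\nu(\chi_g-\chi'_g)$ between $X$ and $Y$. The divisors $E$ correspond to the lattice points of $\Pi(V_Z)$. If a lattice point is interior to a cell, then $E$ maps to the closed stratum of that cell. This map is locally a proper toric fibration with connected fibres, so $E$ and the stratum have the same $\chi(\cO)$.

We therefore fix a closed boundary stratum $W \subset M$, lying over cusps in exactly $g-m$ coordinates, and compare $W/H$ with $\pi^{-1}(W)$.

Suppose first that $W$ does not lie over $U$. Then $m<g$ and $W \cong (\bP^1)^r\times M_m$ for some $r$. If $m>0$, the group $H$ restricts to the group used for $M_m$. By Lemma 5 and its proof, a vector bundle $\xi$ from $B_m$ has Euler characteristic $\chi_m\,\mathrm{rk}\,\xi$ on $W/H$, and $\chi'_m\,\mathrm{rk}\,\xi$ on $\pi^{-1}(W)$. This also holds for $m=0$, with $\chi_0=1$ and $\chi'_0=p$.

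If $W$ does lie over $U$, it is cut out in one of the strata just considered, or in $M$, by a divisor pulled back from $B_m$. Then $\chi(\cO)$ vanishes on both $W/H$ and $\pi^{-1}(W)$. We are left with three cases.

\emph{The case $m=0$.} Fix a corner whose polygons have $k_1,\dots,k_g$ sides, and fix positive values $o_i = \mathrm{ord}(t_i)$ with sum $\nu$. There are $\prod k_io_i$ such lattice points in $\Pi(V_M)$. Each of the $p-1$ non-zero classes modulo the lattice of $\Pi(V_M)$ contains another $\prod k_io_i$ lattice points of $\Pi(V_X)$. So the total contribution is $p\prod k_io_i$ for both $X$ and $Y$.

\emph{The case $m=1$.} The contributions agree, because $\chi_1=\chi'_1$.

\emph{The case $m=2$.} Here $g=3$. For each of the three coordinates, the dilated polygons have $12\ell\nu$ lattice points. So the contributions differ by $36\ell\nu(\chi_2-\chi'_2)$.

By \eqref{deltas}, the differences in the Proposition are $\nu(p^2-1)\ell^2\,(1,1,4)$ for $g=2$, and
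\begin{equation*}
\nu(p^2-1)\ell^3\,\big(p+2,\ p+2,\ 6(p+2)-36\big)
\end{equation*}
for $g=3$.
\end{proof}

\section{A Duality in Characteristic Two}

In this section $p=2$, and we reset the notation. An intersection of quadrics is dual to a sheaf of even Clifford algebras \cite{BO, Kuz}. For a sum of squares in characteristic two the Clifford algebra is commutative, which suggests that the dual should again be a variety. We prove this directly, with an explicit kernel.

Let $V$ be a vector bundle of rank four on a smooth projective variety $Z$. Write $V^{(2)}$ for its pullback by Frobenius, and $x^{(2)} \in V^{(2)}$ for the pullback of a vector $x$. Let $G$ be the Grassmann bundle of planes in $V^{(2)}$, with tautological sequence
\begin{equation*}
0 \to U \to V^{(2)} \to W \to 0.
\end{equation*}
Let $B \to G$ be a smooth projective morphism with $B$ connected. Over $B$, and with $\bP$ denoting the space of lines, put
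\begin{equation*}
X = \{x \in \bP(V) : x^{(2)} \in U\}, \qquad Y = \{z \in \bP(V^\vee) : z^{(2)} \in U^\perp\}.
\end{equation*}
When $B=G$ these are $\bP^2$-bundles over $\bP_Z(V)$ and $\bP_Z(V^\vee)$. So in general they are smooth projective varieties, of dimension $n = \dim B+1$. In suitable coordinates, every closed fibre of $X$ or $Y$ over $B$ is the quadruple line
\begin{equation*}
\{x_3^2 = x_4^2 = 0\} \subset \bP^3,
\end{equation*}
which has trivial dualizing sheaf.

The pairing $\langle x,z\rangle$ is a section of $\cO(1,1)$ on $X\times_BY$. Its square is $\langle x^{(2)},z^{(2)}\rangle$, which vanishes. Let $P$ be the structure sheaf of the zero scheme of $\langle x,z\rangle$.

\begin{prop}
The functor $\Phi_P : D(Y) \to D(X)$ is an equivalence.
\end{prop}

\begin{proof}
\underline{Step 1:} $P$ is flat over $Y$.

Let $z$ be a closed point of $Y$ over $b \in B$. Choose coordinates so that $X_b$ is the curve displayed above and $z$ is the linear form $x_3$. The complex
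\begin{equation}\label{periodic}
\cdots \to \cO_{X_b}(-1) \xrightarrow{\ x_3\ } \cO_{X_b} \xrightarrow{\ x_3\ } \cO_{X_b}(1) \to \cdots
\end{equation}
is exact. So the complex with terms $\cO(j,j)$ and differential $\langle x,z\rangle$ is exact on the fibres over $Y$, and its cokernels are flat. Thus $P_z = \Phi_P(k(z))$ is the structure sheaf of the plane conic $C_z = \{x_3 = x_4^2 = 0\}$. In particular $\Hom(P_z,P_z)=k$.

\underline{Step 2:} $\Ext^*_X(P_z,P_{z'})=0$ for $z \neq z'$.

We may assume that $z$ and $z'$ lie over the same point $b$, and that $z=x_3$ and $z'=x_4$. The cohomology sheaves of the derived restriction of $P_z$ to $X_b$ are sums of copies of $P_z$. So it is enough to prove the vanishing on $X_b$. By \eqref{periodic}, the complex $\mathbf{R}\mathcal{H}om_{X_b}(P_z,P_{z'})$ is
\begin{equation*}
P_{z'} \xrightarrow{\ x_3\ } P_{z'}(1) \xrightarrow{\ x_3\ } P_{z'}(2) \to \cdots.
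\end{equation*}
Its only cohomology sheaf is the kernel on the left. This is $\cO(-1)$ on the reduced line, and it has no cohomology.

\underline{Step 3:} The Kodaira--Spencer map $T_zY \to \Ext^1(P_z,P_z)$ is injective.

It factors through the space $\Hom(I_{C_z},\cO_{C_z})$ of embedded deformations. That space injects into $\Ext^1(P_z,P_z)$, because $\Hom(\cO_{C_z},\cO_{C_z}) = \Hom(\cO_X,\cO_{C_z})$. Suppose that a tangent vector does not move $C_z$ in $X$. Then it does not move $b$, so it has the form $z+\epsilon z'$ for a linear form $z'$ which vanishes on $C_z$. Hence $z'$ is a multiple of $z$, and the tangent vector is zero.

\underline{Step 4:} The equivalence.

We follow Bridgeland \cite{Bri}. Let $\Lambda$ be the left adjoint of $\Phi_P$, and put $K = \Lambda(P_z)$. The group $\Ext^i(K,k(z')) = \Ext^i(P_z,P_{z'})$ vanishes unless $z'=z$ and $0 \leq i \leq n$. So $K$ is supported at $z$, where it is a complex of free modules in degrees $[-n,0]$. By the acyclicity lemma it is a sheaf.

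The counit $K \to k(z)$ is non-zero, hence surjective. Let $K'$ be its kernel. Since $\Hom(K,k(z))=k$, there is an exact sequence
\begin{equation*}
0 \to \Hom(K',k(z)) \to \Ext^1(k(z),k(z)) \to \Ext^1(K,k(z)).
\end{equation*}
The last map is the one in Step 3, so $K'=0$. Therefore $\Phi_P$ is bijective on Ext groups between points, and it is fully faithful by \cite[Lemma 2]{Ola}. Finally, $\dim X = \dim Y$ and $P_z\otimes\omega_X \cong P_z$, so $\Phi_P$ is an equivalence by \cite[Corollary 1.56]{Huy}.
\end{proof}

We compute in Chow rings with rational coefficients. Write the Chern roots of $U$ as $\frac12c_1(U)\pm u$, and those of $W$ as $\frac12c_1(W)\pm v$. Put $\theta = \frac12(c_1(W)-c_1(U))$. Then the roots of $T_{G/Z} = U^\vee\otimes W$ are $\theta\pm u\pm v$. Let $f$ denote either of the projections to $B$.

\begin{lemma}
Both $c_1(X)$ and $c_1(Y)$ are the pullback of $c_1(T_{B/G})+c_1(Z)+3\theta$, and
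\begin{equation*}
f_*c(T_X)-f_*c(T_Y) = 12\,(u^2-v^2)\,c(T_{B/G})\,c(T_Z).
\end{equation*}
\end{lemma}

\begin{proof}
The variety $X$ is the zero scheme of a regular section of $W(2)$ on $\bP(V)$, and the Chern roots of $V$ are half those of $U\oplus W$. Passing from $X$ to $Y$ replaces $(U,W)$ by $(W^\vee,U^\vee)$, which fixes $\theta$ and exchanges $u$ with $v$. The virtual relative tangent bundle $T_{X/B}$ has first Chern class $c_1(V)-c_1(W) = -\theta$, which gives the first assertion.

Compute $f_*c(T_{X/B})$ by the residue formula for $\bP(V) \to B$. The Euler class of $W(2)$ kills the terms for the two roots which come from $W$. With $m = 1+\theta$, the other two terms give
\begin{equation*}
f_*c(T_{X/B}) = \sum_\pm\Big(1\pm\frac1u\Big)\frac{(m+1\pm u)^2-v^2}{(m\pm u)^2-v^2}.
\end{equation*}
The product of the two denominators is $c(T_{G/Z})$. Multiplying by it, we get
\begin{equation*}
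f_*c(T_{X/B})\,c(T_{G/Z}) = 2c(T_{G/Z})+4m^3-2m^2-4m-4m(u^2+v^2)+6(u^2-v^2).
\end{equation*}
Every term except the last is symmetric in $u$ and $v$.
\end{proof}

\begin{prop}
In characteristic two there are pairs of derived equivalent smooth projective varieties, of dimensions $6$, $7$ and $8$, for which $e(X)-e(Y)$ is a non-zero multiple of
\begin{equation*}
a^2s^3(a+3s), \qquad a^2s^3(3a^2+12as+8s^2), \qquad a^5s^3,
\end{equation*}
respectively.
\end{prop}

\begin{proof}
First let $Z$ be a point. Then $\delta = u^2-v^2 = c_2(W)-c_2(U)$ satisfies $\delta\, c_1(U)=0$ and $\int_G\delta\, c_2(U)=-1$. Take $B = \bP(U\oplus\cO^{\oplus r})$, with relative hyperplane class $\xi$. Then $\int_B\delta\,\xi^{r+3}=1$ and $\int_B\delta\, c_2(U)\,\xi^{r+1}=-1$. Writing $[\xi^j]$ for the coefficient of $\xi^j$, Lemma 6 gives
\begin{equation*}
e(X)-e(Y) = 12s^3\Big([\xi^{r+3}]\exp((r+2)a\xi)(1+s\xi)^{r+2}-s^2[\xi^{r+1}]\exp((r+2)a\xi)(1+s\xi)^r\Big).
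\end{equation*}
This is $16a^2s^3(a+3s)$ for $r=0$, and $\frac{27}{2}a^2s^3(3a^2+12as+8s^2)$ for $r=1$.

Next take $Z=\bP^3$, $V = \cO(1)\oplus\cO^{\oplus 3}$ and $B=G$. Let $y_1,\dots,y_4$ be formal Chern roots of $V^{(2)}$, and put $\theta_i = y_1+y_{i+1}-\frac12\sum y_j$ for $i=1,2,3$. In the residue formula for $G \to Z$, the term in which $U$ has roots $y_1,y_2$ has $\theta=-\theta_1$ and $u^2-v^2=\theta_2\theta_3$. Its Euler class is $(\theta_1^2-\theta_2^2)(\theta_1^2-\theta_3^2)$. Passing to the complementary pair of roots changes the signs of $\theta$ and $u^2-v^2$. So $\theta^j(u^2-v^2)$ pushes forward to
\begin{equation*}
((-1)^j-1)\,\theta_1\theta_2\theta_3\sum_{\text{cyclic}}\frac{\theta_1^{j-1}}{(\theta_1^2-\theta_2^2)(\theta_1^2-\theta_3^2)}.
\end{equation*}
This vanishes for $j<5$, and it is $-2\theta_1\theta_2\theta_3$ for $j=5$. For our $V$, each $\theta_i$ is the hyperplane class of $\bP^3$. Hence $e(X)-e(Y) = -24s^3(3a)^5/5!$.
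\end{proof}

\noindent \textbf{Remark.} The two sixfolds are $\bP^1$-bundles over a $\bP^2$-bundle over $\bP^3$. Their numbers $c_1^2c_4$ differ by $96$, and so do their numbers $c_1^3c_3$.

\section{The Ideal of Derived Equivalent Pairs}

We begin with the positive half of the Theorem, which is standard.

\begin{lemma}
Over any field, $c_n$ and $c_1^n$ are derived invariants.
\end{lemma}

\begin{proof}
The dimension $n$ is a derived invariant \cite[Proposition 4.1]{Huy}. By Orlov's theorem an equivalence has a kernel, so it induces an equivalence $D(X\times X) \cong D(Y\times Y)$ which preserves $\cO_\Delta$ \cite[Section 6.1]{Huy}. Hence it preserves $\chi(\cO_\Delta,\cO_\Delta) = (-1)^nc_n$.

An equivalence commutes with Serre functors, hence with multiplication by $[\omega_X]-1$ on the Grothendieck group. So it preserves the bilinear form
\begin{equation*}
\chi\big(K,([\omega_X]-1)^nK'\big) = (-1)^n\,\mathrm{rk}(K)\,\mathrm{rk}(K')\,c_1^n.
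\end{equation*}
The set of values of this form determines $c_1^n$ up to sign, and its values for $K=K'$ determine the sign.
\end{proof}

Let $\mathbf{L}_n$ be the dual of the space of Chern numbers in dimension $n$, so that every smooth projective $n$-fold $X$ has a class $[X] \in \mathbf{L}_n$. The sum $\mathbf{L} = \bigoplus\mathbf{L}_n$ is the rational cobordism ring. It is a polynomial ring on any sequence of elements $x_n \in \mathbf{L}_n$, $n \geq 1$, with $s_n(x_n) \neq 0$; the projective spaces form one such sequence \cite{Hir}.

Let $I \subset \mathbf{L}$ be spanned by the differences $[X]-[Y]$ of derived equivalent varieties over $k$. A Fourier--Mukai equivalence between $X$ and $Y$ induces one between $X\times\bP^m$ and $Y\times\bP^m$, so $I$ is an ideal by Orlov's theorem. A Chern number or a genus is a derived invariant exactly when it vanishes on $I$.

\begin{proof}[Proof of Theorem]
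Put $x_1 = \frac12[\bP^1]$. Let $x_2$ have $c_1^2=0$ and $c_2=1$, and let $x_3$ have $c_1^3=c_1c_2=0$ and $c_3=1$. Then $s_2(x_2)=-2$ and $s_3(x_3)=3$. Writing $b=a+s$, we have
\begin{equation*}
e(x_1)=b, \qquad e(x_2)=s^2, \qquad e(x_3)=s^3.
\end{equation*}
Let $x_4$ be the difference of the fourfolds in Proposition 3. Since $e(x_4)=0$, every Chern monomial other than $c_2^2$ vanishes on $x_4$. Since $\chi(\cO)$ does not vanish on it, $s_4(x_4) = 2c_2^2(x_4) \neq 0$. For $n \geq 5$ put $x_n = [F_n^+]-[F_n^-]$. By Lemma 2, $\mathbf{L} = \bQ[x_1,x_2,\dots]$, and the ideal $J = (x_4,x_5,\dots)$ lies in both $I$ and $\ker e$. The image of $e$ is therefore the ring $A = \bQ[b,s^2,s^3]$, and
\begin{equation*}
\ker e = J+(x_2^3-x_3^2).
\end{equation*}

Let $y \in I\cap\ker e$ be the difference of the sixfolds in Proposition 3. We show that $y \notin J$, using the Chern number
\begin{equation*}
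\psi = \chi(\Omega^1)+7\chi(\cO)-\chi(\omega^{\otimes 2})
\end{equation*}
in dimension six. It vanishes on $x_6$ and on $x_1x_5$, by Lemma 2 and the K\"unneth formula. For a surface $S$ we have $\chi(\Omega^1_S) = c_1^2-10\chi(\cO_S)$ and $\chi(\omega_S^{\otimes 2}) = c_1^2+\chi(\cO_S)$. By Proposition 3, $\psi(x_4[S])$ is therefore a multiple of
\begin{equation*}
\big(4\chi(\cO_S)+\chi(\Omega^1_S)\big)+7\chi(\cO_S)-\chi(\omega_S^{\otimes 2}) = 0.
\end{equation*}
So $\psi$ vanishes on $J\cap\mathbf{L}_6$. On the other hand, $\psi(y)$ is a positive multiple of
\begin{equation*}
6p-24+6(p+2) = 12(p-1) \neq 0.
\end{equation*}
Thus $y$ is a non-zero multiple of $x_2^3-x_3^2$ modulo $J$, and $\ker e \subset I$. A derived invariant Chern number therefore factors through $e$, so it is a combination of the coefficients of $e$. This proves (1).

Now let $p=2$. Since
\begin{equation*}
3b(a+3s)-(3a^2+12as+8s^2) = s^2,
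\end{equation*}
Proposition 5 shows that $e(I)$ contains $a^2s^3N$, where $N \subset \bQ[b,s]$ is the $A$-module generated by $b+2s$, $s^2$ and $(b-s)^3$. This module contains $s^2(b+2s)-bs^2 = 2s^3$, so it contains all of $s^2\bQ[b,s]$. Modulo $s^2$, in degree $d \geq 3$, it contains the independent elements $b^{d-1}(b+2s)$ and $b^{d-1}(b-3s)$. So $N$ contains every form of degree at least three.

For $n \geq 8$, it follows that $e(I)$ contains every monomial of degree $n$ which is divisible by $a^2s^3$. The coefficients in $e$ of the remaining monomials are multiples of $c_n$, $c_1c_{n-1}$, $c_1^{n-2}c_2$ and $c_1^n$. This proves (2).

Finally, a derived invariant genus factors through a homomorphism $A \to \mathbf{C}$. Since $\bQ[a,s]$ is integral over $A$, the genus is obtained from $e$ by giving complex values to $a$ and $s$. By Proposition 5 these values satisfy $a^5s^3=0$. If $a=0$ the genus is $s^nc_n$, and if $s=0$ it is $a^nc_1^n/n!$. Both are derived invariants by Lemma 7, which proves (3).
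\end{proof}

\end{document}
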